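\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks, linkcolor=red, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\cj}[2]{{}^{#1}{#2}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}

\title{A characterization of groups with the ISR property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countable group with no non-trivial normal FC-subgroup. We prove that $G$ has the invariant von Neumann subalgebras rigidity (ISR) property: each conjugation invariant von Neumann subalgebra of $L(G)$ equals $L(H)$ for a normal subgroup $H$. This covers all groups with trivial amenable radical, as conjectured by Chifan, Das and Sun, and all infinite simple groups. The hypothesis is also necessary, unless $G$ has a non-trivial normal elementary abelian $2$-subgroup. For an arbitrary countable group, we show that the ISR property is equivalent to a condition on centralizers together with rigidity of the actions on the duals of the abelian normal subgroups.
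\end{abstract}

\maketitle

\section{Introduction}

A von Neumann subalgebra $P$ of the group von Neumann algebra $L(G)$ of a countable group $G$ is called \emph{invariant} if $gPg^{-1}=P$ for all $g\in G$. The obvious examples are the algebras $L(H)$ with $H\lhd G$. Following Amrutam and Jiang \cite{aj}, one says that $G$ has the \emph{ISR property} if there are no others.

After work on invariant subfactors in \cite{ab,cd}, Kalantar and Panagopoulos \cite{kp} proved this property for a class of higher rank lattices. Negatively curved groups were treated in \cite{aj} and by Chifan, Das and Sun, who conjectured that every group with trivial amenable radical has the ISR property \cite[Section 5.2]{cds}. For such groups, Amrutam, Hartman and Oppelmayer \cite{aho} excluded non-trivial amenable invariant subalgebras. Dudko and Jiang \cite{dj} deduced the conjecture under the extra assumption that the regular character is non-factorizable.

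The first infinite amenable example was the finitary permutation group $S_{\mathbb N}$, due to Jiang and Zhou \cite{jz}. Their proof rests on Thoma's classification of characters. The ISR property is now also known for approximately finite groups \cite{dj}, certain semidirect products \cite{adjs}, and Thompson's group $F$ \cite{ad}. Recently, Amrutam, Klisse and Pagliero \cite{akp} proved it for all mixed identity-free groups and their finite products; see \cite{aghj} for a random version.

Two sources of counterexamples have been known from the start. Recall that an \emph{FC-group} is a group all of whose conjugacy classes are finite. If $N\lhd G$ is a non-abelian FC-group, one takes the center of $L(N)$ \cite{cds}. If $N\lhd G$ is abelian and not an elementary $2$-group, one takes the elements of $L(N)$ with symmetric Fourier coefficients \cite[Example 3.5]{aj}. Our first theorem says that every failure of the ISR property involves a normal FC-subgroup.

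\begin{thm}\label{thm: main}
Let $G$ be a countable group with no non-trivial normal FC-subgroup. Then $G$ has the ISR property.
\end{thm}

The hypothesis says that every non-trivial normal subgroup of $G$ is i.c.c. It holds for $S_{\mathbb N}$, so the main theorem of \cite{jz} is a special case. The conjecture of Chifan, Das and Sun is another.

\begin{cor}\label{cor: examples}
The following countable groups have the ISR property:
\begin{enumerate}
\item all groups with trivial amenable radical;
\item all infinite simple groups;
\item all finitely generated just-infinite groups that are not virtually abelian.
\end{enumerate}
\end{cor}

The converse of Theorem \ref{thm: main} is false. By \cite{adjs}, some infinite groups with a non-trivial normal elementary abelian $2$-subgroup have the ISR property, while the lamplighter group does not. To cover all groups, we need a definition. For an abelian normal subgroup $V\lhd G$, we identify $L(V)$ with $L^\infty(\widehat V)$, where the dual group $\widehat V$ carries its Haar measure and the action of $G$ induced by conjugation.

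\begin{definition}\label{def: rigid}
An abelian normal subgroup $V\lhd G$ is \textbf{rigid} if the following hold.
\begin{itemize}
\item[(R1)] Every factor of $G\curvearrowright\widehat V$ is algebraic, i.e., every invariant von Neumann subalgebra of $L(V)$ equals $L(V_0)$ for a subgroup $V_0\le V$.
\item[(R2)] Every $G$-equivariant measurable map from $\widehat V$ to the space of subgroups of $C_G(V)/V$ is essentially constant.
\item[(R3)] Let $V_0\le V\le N\le C_G(V)$ be normal subgroups of $G$. Then every $G$-equivariant homomorphism $\theta\colon N\to\cU(L(V))/\cU(L(V_0))$ that extends the canonical map on $V$ satisfies $\theta(N)=\theta(V)$.
\end{itemize}
\end{definition}

\begin{thm}\label{thm: characterization}
A countable group $G$ has the ISR property if and only if
\begin{itemize}
\item[(i)] for every $N\lhd G$, each element of $G$ that centralizes a finite index subgroup of $N$ centralizes $N$, and
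\item[(ii)] every abelian normal subgroup of $G$ is rigid.
\end{itemize}
\end{thm}

Condition (ii) belongs to commutative ergodic theory. We do not turn it into an algebraic condition for elementary abelian $2$-groups, and we do not know whether (R3) follows from the other conditions. In all other cases the answer is purely algebraic.

\begin{cor}\label{cor: iff}
Let $G$ be a countable group with no non-trivial normal elementary abelian $2$-subgroup. Then $G$ has the ISR property if and only if it has no non-trivial normal FC-subgroup. In particular, a countable torsion-free group has the ISR property if and only if it has no non-trivial abelian normal subgroup.
\end{cor}

One of our lemmas also settles, for i.c.c.\ groups, the question in \cite{aghj} whether the ISR property passes to direct products.

\begin{proposition}\label{prop: sums}
A finite or countable direct sum of i.c.c.\ groups with the ISR property has the ISR property.
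\end{proposition}

Here is an outline of the proof of Theorem \ref{thm: main}, which uses no characters. Let $E$ be the trace preserving conditional expectation onto an invariant subalgebra $P$, and let $Q=P'\cap L(G)$. Since $g^{-1}E(g)\in Q$, it suffices to show that the normal subgroups generated by the Fourier supports of $P$ and of $Q$ commute. As in \cite{akp}, we conjugate by an element of an ultrapower of $G$. There the conjugating element is free from $G$, whereas we only need two subgroups to intersect trivially. This already prevents cancellation in a product $ab$ with $a\in P$ and $b$ a conjugate of an element of $Q$. The identity $ab=ba$ then gives $FK=KF$ for all level sets $F$ and $K$ of the moduli of their Fourier coefficients. These sets are finite, and a group theoretic argument shows that they commute elementwise. For Theorem \ref{thm: characterization}, we run the same argument over the dual of a central subgroup.

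\subsection*{Structure of the paper}
Section \ref{section: preliminaries} contains the group theory, the main points being Propositions \ref{prop: bounded} and \ref{prop: generic}. Section \ref{section: proofs} contains the proofs of the results stated above.

\subsection*{Notations and conventions}
\begin{itemize}
\item We write $\cj{g}{x}=gxg^{-1}$. For a set $X$, we put $\cj{g}{X}=gXg^{-1}$ and $\cj{X}{y}=\{\cj{x}{y}:x\in X\}$, and $X^r$ is the set of products of $r$ elements of $X$.
\item Two subsets $F,K$ of a group \emph{permute} if $FK=KF$. An element $g$ \emph{normalizes} $K$ if $\cj{g}{K}=K$.
\item For $H\le G$, we put $\FC_G(H)=\{g\in G:\cj{H}{g}\text{ is finite}\}$. This is a subgroup, and it does not change if $H$ is replaced by a finite index subgroup. Condition (i) reads $\FC_G(N)=C_G(N)$.
\item A \emph{level set} of a non-negative square summable function $\alpha$ is a non-empty set $\alpha^{-1}(r)$ with $r>0$. Level sets are finite.
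\item Subalgebras are unital von Neumann subalgebras. We identify $g\in G$ with the corresponding unitary in $L(G)$. The canonical trace is $\tau$, and all conditional expectations preserve it.
\end{itemize}

\section{Preliminaries}\label{section: preliminaries}

We begin with the lemma that produces permuting finite sets.

\begin{lem}\label{lem: level sets}
Let $A,B$ be subgroups of a group with $A\cap B=\{e\}$. Let $\alpha\in\ell^2(A)$ and $\beta\in\ell^2(B)$ be non-negative, and suppose that for every group element $r$,
\[
\sum_{ab=r}\alpha(a)\beta(b)=\sum_{ba=r}\alpha(a)\beta(b),
\]
where $a\in A$ and $b\in B$. Then every level set of $\alpha$ permutes with every level set of $\beta$.
\end{lem}

\begin{proof}
Each sum has at most one term. Call $\alpha(a)\beta(b)$ the weight of $(a,b)$. For every pair $(a,b)$ of positive weight, there is a unique pair $(a',b')$ with $ab=b'a'$, and it has the same weight. Call $(a,b)$ \emph{bad} if $\beta(b')\ne\beta(b)$, or equivalently $\alpha(a')\ne\alpha(a)$.

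Suppose that bad pairs exist. The weights are square summable, so there is a bad pair $(a,b)$ of maximal weight. Assume first that $\beta(b')>\beta(b)$, and let $K$ be the level set containing $b'$. For $y\in K$, the pair $(a,y)$ has larger weight, so it is not bad and $ay\in KA$. Thus left multiplication by $a$ maps the finite set $\{yA:y\in K\}$ into itself, hence onto itself. This set contains $abA=b'A$, so it contains $bA$. Since $A\cap B=\{e\}$, we get $b\in K$, a contradiction.

Otherwise $\alpha(a')>\alpha(a)$. Let $F$ be the level set containing $a'$. In the same way, right multiplication by $b$ permutes $\{Bx:x\in F\}$. This set contains $Bab=Ba'$, so $a\in F$, again a contradiction.

Hence $FK\subseteq KF$ for all level sets $F$ of $\alpha$ and $K$ of $\beta$. Both sides have $|F||K|$ elements.
\end{proof}

For the rest of this section, we fix groups $\Lambda\lhd\Gamma$ such that
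\begin{equation}\label{eq: standing}
\text{no non-trivial FC-subgroup of $\Lambda$ is normal in $\Gamma$.}\tag{$*$}
\end{equation}
Theorem \ref{thm: main} only needs $\Lambda=\Gamma$. If $N\le\Lambda$ is normal in $\Gamma$, then $\FC_N(N)$ is trivial by \eqref{eq: standing}. In particular, $N$ has trivial center.

The next lemma is close in spirit to Trofimov's work on bounded automorphisms of graphs \cite{tro}. The first half of its proof is the argument behind Dietzmann's lemma \cite[Section 14.5]{rob}.

\begin{lem}\label{lem: finite displacement}
Let $y\in\Lambda$ and $X=\cj{\Gamma}{y}\cup\cj{\Gamma}{(y^{-1})}$. If $\cj{X}{y}$ is finite, then $y=e$.
\end{lem}

\begin{proof}
Put $N=\langle X\rangle$ and $n=|\cj{X}{y}|$. For every $z\in X$, we have $|\cj{X}{z}|=n$, and hence $|\cj{X^r}{z}|\le n^r$.

We first show that $N$ is torsion-free. Let $c\in N$ have finite order $d$, and put $Y=\cj{\Gamma}{c}$. Fix $z\in X$. Since $Y\subseteq X^r$ for some $r$, we can write $\cj{Y}{z}=\{\cj{c_1}{z},\dots,\cj{c_l}{z}\}$ with $c_i\in Y$. Every point of $\cj{\langle Y\rangle}{z}$ has the form $\cj{y_1\cdots y_p}{z}$ with $y_j\in Y$. Take $p$ minimal.

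We may replace $y_p$ by some $c_i$ without changing the point. We then move this $c_i$ to the left end of the word, which replaces the other letters by conjugates, still in $Y$. Repeating this with the remaining $p-1$ letters, we may assume that every letter is one of $c_1,\dots,c_l$. If $p>l(d-1)$, some $c_i$ occurs $d$ times. Moving these occurrences to the left and cancelling them gives a shorter word. Hence $p\le l(d-1)$, and $\cj{\langle Y\rangle}{z}$ is finite. As $X$ generates $N$, every element of $N$ has a finite $\langle Y\rangle$-orbit. So $\langle Y\rangle$ is an FC-group, and $c=e$ by \eqref{eq: standing}.

Now let $x,z\in X$, and put $m=n!$ and $a=z^m$. Conjugation by $z$ permutes $\cj{X}{z}$. Thus $a$ commutes with $\cj{x}{z}$, and hence with $c=a\,(\cj{x}{a})^{-1}$. From $\cj{a}{x}=cx$ we get $c^jx=\cj{a^j}{x}\in X$ for all $j\geq 0$. For $u\in X$, two of the elements $\cj{c^jx}{u}$, $0\le j\le n$, must coincide. So $c^m$ commutes with $\cj{x}{u}$ for every $u\in X$, and is therefore central in $N$. It follows that $c^m=e$, and so $c=e$. Since $x$ was arbitrary, $a$ is central in $N$. Hence $z^m=e$, and $z=e$.
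\end{proof}

\begin{proposition}\label{prop: bounded}
Let $W\le\Lambda$ be normal in $\Gamma$. Suppose that for every $w\in W$ there is a finite set $U\subseteq\Gamma$ with the following property: for every $h\in W$, there is a finite set $F\subseteq\Gamma$ such that
\begin{equation}\label{eq: bounded}
h\,(\cj{t}{w})\in(\cj{t}{U})F\qquad\text{for all }t\in\Gamma.
\end{equation}
Then $W=\{e\}$.
\end{proposition}

\begin{proof}
Suppose not. The hypothesis passes to smaller normal subgroups of $\Gamma$. So we may assume that $W=\langle X\rangle$, where $X$ consists of the conjugates of $w_0^{\pm1}$ for some $w_0\ne e$. We call a group \emph{$L$-residual} if its homomorphisms to groups of order at most $L$ separate its points.

\textbf{Step 1}: $W$ is $L$-residual for some $L$.

Choose one set $U$ that works for both $w_0$ and $w_0^{-1}$, and put $n=|U|$. For each $x\in X$, fix $t_x$ with $x=\cj{t_x}{(w_0^{\pm1})}$. Given an ultrafilter $q$ on $X$, let $W_q$ be the subgroup of all $h\in W$ for which $x\mapsto x^{-1}hx$ is constant on a member of $q$.

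By \eqref{eq: bounded}, for each $h\in W$ there are $u_h\in U$ and $f_h\in\Gamma$ such that $hx=(\cj{t_x}{u_h})f_h$ for $q$-almost all $x$. If $u_h=u_{h'}$, then $x^{-1}h^{-1}h'x=f_h^{-1}f_{h'}$ for $q$-almost all $x$, so $h^{-1}h'\in W_q$. Therefore $[W:W_q]\le n$.

Let $y$ belong to all the subgroups $W_q$. Then $\cj{X}{y}$ is finite. Indeed, otherwise $x\mapsto x^{-1}yx$ is injective on an infinite subset of $X$, and $y\notin W_q$ for any free ultrafilter $q$ containing that subset. Since $X$ is conjugation invariant, $\cj{X^r}{y}$ is then finite for all $r$. Some $X^r$ contains all conjugates of $y^{\pm1}$, so $y=e$ by Lemma \ref{lem: finite displacement}. The actions on the sets $W/W_q$ now show that $W$ is $n!$-residual.

\textbf{Step 2}: there are $L$, a subgroup $W_1\le W$, an element $w\in W_1$, and epimorphisms $\pi_i\colon W_1\to S_i$, $i\ge1$, with distinct kernels, such that each $S_i$ is non-abelian simple of order at most $L$ and $\pi_i(w)\ne e$.

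Choose a non-trivial $L$-residual subgroup $W_1\le W$, normal in $\Gamma$, with $L$ as small as possible. Let $R$ be the intersection of the kernels of all epimorphisms from $W_1$ onto simple groups of order at most $L$. Then $R\lhd\Gamma$, and $R$ has proper image in every non-trivial quotient of $W_1$ of order at most $L$. So $R$ is $(L-1)$-residual, and hence trivial.

By \eqref{eq: standing}, there is $w\ne e$ in $[W_1,W_1]$. Its $W_1$-conjugates are separated by the epimorphisms onto simple groups of order at most $L$ that do not kill $w$, and these groups are non-abelian. Since $\cj{W_1}{w}$ is infinite, infinitely many kernels occur.

\textbf{Step 3}: we derive a contradiction.

Take $U,F$ as in \eqref{eq: bounded} for this $w$ and for $h=w$. Replacing $t$ by $s^{-1}t$ and conjugating by $s$, we can color each $(s,t)\in\Gamma\times\Gamma$ by a pair $(u,f)\in U\times F$ such that
\[
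(\cj{s}{w})(\cj{t}{w})=(\cj{t}{u})(\cj{s}{f}).
\]
Given $s_1,s_2,t_1,t_2$, put $x_i=\cj{s_i}{w}$ and $y_j=\cj{t_j}{w}$. If the four pairs $(s_i,t_j)$ have the same color, then $y_j^{-1}x_1^{-1}x_2y_j=(\cj{s_1}{f})^{-1}(\cj{s_2}{f})$ for $j=1,2$. In that case
\begin{equation}\label{eq: commute}
x_1^{-1}x_2\ \text{ commutes with }\ y_1y_2^{-1}.
\end{equation}

Fix $r$. As the $S_i$ are non-abelian simple and the kernels are distinct, the map $W_1\to S_1\times\dots\times S_r$ is onto. Choose $s_1,s_2,t_1,t_2$ independently and uniformly from a transversal of its kernel. Some color has density at least $(|U||F|)^{-1}$. By two applications of the Cauchy--Schwarz inequality, \eqref{eq: commute} holds with probability at least $(|U||F|)^{-4}$.

On the other hand, let $Y_i$ be the conjugacy class of $\pi_i(w)$ in $S_i$. Each of $Y_i^{-1}Y_i$ and $Y_iY_i^{-1}$ generates the non-abelian simple group $S_i$. So the image of \eqref{eq: commute} in $S_i$ fails with probability at least $L^{-4}$, and these events are independent for $1\le i\le r$. Thus $(|U||F|)^{-4}\le(1-L^{-4})^r$, which is false for large $r$.
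\end{proof}

By B.~H.~Neumann's lemma \cite{neu}, a group is not a finite union of cosets of subgroups of infinite index. We use it in the following form. If a group acts on a set, $S$ and $T$ are finite subsets, and all points of $T$ have infinite orbits, then some group element moves $T$ off $S$.

\begin{proposition}\label{prop: generic}
Let $h\in\Lambda$, and let $S\subseteq\Lambda$ and $T_0\subseteq\Lambda\setminus\{e\}$ be finite. Suppose that $h$ normalizes $\cj{g}{T_0}$ for every $g\in\Gamma$ with $S\cap\cj{g}{T_0}=\emptyset$. Then $h$ commutes with every element of $T_0$.
\end{proposition}

\begin{proof}
Call a subset $T\subseteq T_0$ \emph{admissible} if $h$ normalizes $\cj{g}{T}$ whenever $S\cap\cj{g}{T}=\emptyset$. Let $N=\langle\cj{\Gamma}{h}\rangle$ and $Z=C_\Lambda(N)$. Both are normal in $\Gamma$. We will show that $T_0\subseteq Z$.

\textbf{Step 1}: $T_0\setminus Z$ is admissible.

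Suppose that $S\cap\cj{g}{(T_0\setminus Z)}=\emptyset$. Since $\FC_Z(Z)$ is trivial, the elements of $\cj{g}{T_0}$ with finite $Z$-orbit lie outside $Z$, and hence outside $S$. Apply Neumann's lemma to the finite index subgroup of $Z$ that fixes them. We obtain $z\in Z$ with $S\cap\cj{zg}{T_0}=\emptyset$. Then $h$ normalizes $\cj{zg}{T_0}$. As $h$ commutes with $z$, it normalizes $\cj{g}{T_0}$, and hence $\cj{g}{T_0}\setminus Z$.

Assume from now on that $T_0\not\subseteq Z$. Let $T$ be a minimal non-empty admissible subset of $T_0\setminus Z$.

\textbf{Step 2}: only finitely many conjugates of $T$ meet $S$.

Let $d\in T$ and $R=T\cap\FC_\Gamma(C_\Gamma(d))$. Then $d\in R$. The group $C_\Gamma(R)$ has finite index in $C_\Gamma(d)$, and all points of $T\setminus R$ have infinite orbits under it. Suppose that $S\cap\cj{g}{R}=\emptyset$. By Neumann's lemma, there is $c\in C_\Gamma(R)$ such that $\cj{gc}{(T\setminus R)}$ is disjoint from $S\cup\cj{hg}{R}$. Then $S\cap\cj{gc}{T}=\emptyset$, so
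\[
\cj{hg}{R}=\cj{hgc}{R}\subseteq\cj{gc}{T}=\cj{g}{R}\cup\cj{gc}{(T\setminus R)}.
\]
Hence $\cj{hg}{R}=\cj{g}{R}$. Thus $R$ is admissible, and $R=T$ by minimality.

So $C_\Gamma(T)$ has finite index in $C_\Gamma(d)$ for every $d\in T$. It follows that $\{g:S\cap\cj{g}{T}\neq\emptyset\}$ is a finite union of left cosets of $C_\Gamma(T)$.

\textbf{Step 3}: we derive a contradiction.

The elements that normalize all but finitely many conjugates of $T$ form a normal subgroup of $\Gamma$. By Step 2 it contains $h$, and hence $N$. Put $U=T\cup T^{-1}$. Then
\begin{equation}\label{eq: U}
\begin{gathered}
\text{for each $y\in N$ there is a finite $F\subseteq N$ such that}\\
y\,(\cj{t}{U})\subseteq(\cj{t}{U})F\quad\text{for all }t\in\Gamma.
\end{gathered}
\end{equation}
Indeed, let $F$ consist of $y$ and the elements $x^{-1}yx$, where $x$ runs over the finitely many conjugates of $U$ that $y$ does not normalize.

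The class of finite sets $U$ satisfying \eqref{eq: U} is closed under conjugation. It is also closed under products, because $F\subseteq N$. So every element of $M=\langle\cj{g}{T}:g\in\Gamma\rangle$ lies in such a set. Proposition \ref{prop: bounded} gives $N\cap M=\{e\}$. Hence $M\le Z$, which contradicts the choice of $T$.
\end{proof}

\section{Proofs}\label{section: proofs}

Let $G$ be a countable group, let $P\subseteq L(G)$ be an invariant subalgebra, and let $E$ be the conditional expectation onto $P$. We say that $E$ is \emph{diagonal} on a subgroup $N$ if $E(g)\in\{0,g\}$ for all $g\in N$. The following facts are standard; see \cite{aj,cds,dj}.

\begin{lem}\label{lem: basic}
Let $g\in G$ and $H\le G$.
\begin{enumerate}
\item $L(H)'\cap L(G)\subseteq L(\FC_G(H))$.
\item $E$ commutes with conjugation by $G$. The element $g^{-1}E(g)$ commutes with $C_G(g)$ and with $P$.
\item If $E(g)\in\mathbb Cg$, or if $E(g)\in L(H)\subseteq P$, then $E(g)\in\{0,g\}$.
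\item If $E$ is diagonal on $G$, then $P=L(N)$ for some $N\lhd G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fourier coefficients are square summable, and here they are constant on $H$-conjugation orbits. (2) The first claim follows from the uniqueness of $E$, and it gives the commutation with $C_G(g)$. For $x\in P$, we have $E(g)x=E(gx)=E((\cj{g}{x})g)=(\cj{g}{x})E(g)$. (3) In the first case use $E^2=E$. In the second, $E(g)$ is the expectation of $g$ onto $L(H)$. (4) Take $N=G\cap P$.
\end{proof}

The next proposition is the heart of the paper. Theorem \ref{thm: main} is the case $V=\{e\}$, $C=G$. In that case the space $\Omega$ below is a point, and the measure theory can be ignored.

\begin{proposition}\label{prop: central}
Let $V\le C$ be normal subgroups of $G$, with $V$ central in $C$. Suppose that $V$ satisfies \textup{(R2)}, and that $\Lambda=C/V$ and $\Gamma=G/V$ satisfy \eqref{eq: standing}. If $L(V)\subseteq P\subseteq L(C)$, then $g^{-1}E(g)\in L(V)$ for all $g\in C$.
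\end{proposition}

\begin{proof}
Put $Q=P'\cap L(C)$. This is an invariant subalgebra containing $L(V)$. Let $E_Q$ and $E_V$ be the expectations onto $Q$ and $L(V)$. Write $L(V)=L^\infty(\Omega,\mu)$ with $\Omega=\widehat V$. The group $\Gamma$ acts on $\Omega$ preserving $\mu$, and $\Lambda$ acts trivially.

For $s\in\Gamma$, let $\tilde s\in G$ denote a lift. Every $x\in L(C)$ has an $L^2$-expansion $x=\sum_{s\in\Lambda}\tilde s\,E_V(\tilde s^{-1}x)$. The function $|x|_s=|E_V(\tilde s^{-1}x)|$ on $\Omega$ does not depend on the lift. For $h,k,s\in\Lambda$ and $\xi\in\Omega$, put
\[
\alpha_h^\xi(s)=|E(\tilde h)|_s(\xi),\qquad \beta_k^\xi(s)=|E_Q(\tilde k)|_s(\xi).
\]
These do not depend on the lifts either, since $L(V)\subseteq P\cap Q$. After discarding an invariant null set, we may assume for every $\xi$ that $\alpha_h^\xi,\beta_k^\xi\in\ell^2(\Lambda)$, and that
\[
\alpha^{g\xi}_{ghg^{-1}}(gsg^{-1})=\alpha_h^\xi(s)=\alpha^\xi_{h^{-1}}(s^{-1})\qquad(g\in\Gamma).
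\]
Let $\cF_\xi$ be the family of all level sets of the functions $\alpha_h^\xi$, $h\in\Lambda$. Then $\cF_{g\xi}=\{\cj{g}{F}:F\in\cF_\xi\}$. Each $\cF_\xi$ is closed under inversion and under conjugation by $\Lambda$.

Let $N_\xi$ be the subgroup generated by the members of $\cF_\xi$. Let $D_\xi$ be the union of all finite subsets of $\Lambda$ that permute with every member of $\cF_\xi$. Such subsets are closed under products and inversion, so $D_\xi$ is a subgroup. The maps $\xi\mapsto N_\xi$ and $\xi\mapsto D_\xi$ are equivariant. They are measurable because $\Lambda$ has only countably many finite subsets. By (R2), we may assume that $N_\xi=N$ and $D_\xi=D$ for all $\xi$, where $N,D\lhd\Gamma$.

\textbf{Step 1}: $N\cap D=\{e\}$.

We check the hypothesis of Proposition \ref{prop: bounded}. Let $w\in N\cap D$. There are a finite set $U\ni w$ and a set $A\subseteq\Omega$ of positive measure such that $U$ permutes with all members of $\cF_\xi$ for all $\xi\in A$.

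Let $h\in N$. For every $\xi$, the element $h$ lies in a finite product of members of $\cF_\xi$. So there are a finite set $F\subseteq\Lambda$ and a set $A'$ with $\mu(A')>1-\mu(A)$ such that, for each $\xi\in A'$, some such product $F_\xi$ satisfies $h\in F_\xi\subseteq F$. Given $t\in\Gamma$, pick $\xi\in A'\cap tA$. Then
\[
h\,(\cj{t}{w})\in F_\xi\,(\cj{t}{U})=(\cj{t}{U})F_\xi\subseteq(\cj{t}{U})F,
\]
as required.

For the next two steps, fix $k\in\Lambda\setminus\{e\}$ such that $b=E_Q(\tilde k)$ is non-zero. We have
\begin{equation}\label{eq: diagonal coefficient}
\int\beta_k^\eta(k)\,d\mu(\eta)\ge|\tau(\tilde k^{-1}b)|=\|b\|_2^2>0.
\end{equation}
Hence there is a finite set $K\ni k$ that is a level set of $\beta_k^\eta$ for all $\eta$ in a set $B$ of positive measure. The function $s\mapsto\||b|_s\|_2$ is square summable and invariant under conjugation by $C_\Gamma(k)$. So it is supported in the subgroup $H=\Lambda\cap\FC_\Gamma(C_\Gamma(k))$. In particular, $K\subseteq H$. Fix a free ultrafilter $\omega$ on $\mathbb N$, and view $\Gamma$ inside its algebraic ultrapower $\Gamma^\omega$.

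\textbf{Step 2}: if $g=(g_n)\in\Gamma^\omega$ satisfies $\Lambda\cap\cj{g}{H}=\{e\}$, then $N$ normalizes $\cj{g}{K}$.

We view $L(C)$ inside its tracial ultrapower $L(C)^\omega$. There is a second trace preserving embedding $\sigma(x)=(\tilde g_nx\tilde g_n^{-1})_n$. Since $Q$ is invariant, $\sigma(b)$ commutes with $a=E(\tilde h)$ for every $h\in\Lambda$.

The subalgebra $L(V)^\omega$ is central, and the expectation onto it vanishes on $C^\omega\setminus V^\omega$. For $r\in\Lambda^\omega$ with lift $\tilde r\in C^\omega$, apply this expectation to $\tilde r^{-1}a\sigma(b)=\tilde r^{-1}\sigma(b)a$. We may substitute the $L^2$-expansions of $a$ and $b$, because the products converge in $L^1$. As $\Lambda\cap\cj{g}{H}=\{e\}$, at most one term survives on each side. Taking absolute values, we get
\begin{equation}\label{eq: moduli}
\sum_{s(\cj{g}{t})=r}|a|_s\,\sigma(|b|_t)=\sum_{(\cj{g}{t})s=r}|a|_s\,\sigma(|b|_t),
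\end{equation}
where $s\in\Lambda$ and $t\in H$.

The von Neumann algebra generated by $L(V)$ and $\sigma(L(V))$ is $L^\infty(\Omega\times\Omega,\lambda)$, where $\lambda$ has both marginals equal to $\mu$, and $z\sigma(z')$ is the function $z(\xi)z'(\eta)$. Only countably many of the identities \eqref{eq: moduli} are non-trivial, as $h$ and $r$ vary. So they all hold at some point $(\xi,\eta)$ with $\eta\in B$. Lemma \ref{lem: level sets}, applied to the subgroups $\Lambda$ and $\cj{g}{H}$, shows that $K'=\cj{g}{K}$ permutes with every member of $\cF_\xi$.

Now let $h\in F\in\cF_\xi$. The family $\cF_\xi$ is closed under inversion and under conjugation by $h$. So the sets $(K')^{-1}$ and $\cj{h}{K'}$ also permute with all its members. These members lie in $\Lambda$, so they permute with the finite set
\[
U=\Lambda\cap(K')^{-1}(\cj{h}{K'}).
\]
Thus $U\subseteq D$. For $x\in K'$, write $hx=x'h'$ with $x'\in K'$ and $h'\in F$. Then
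\[
(x')^{-1}(\cj{h}{x})=h'h^{-1}\in U\cap N\subseteq D\cap N=\{e\}.
\]
Hence $h$ normalizes $K'$. Such elements $h$ generate $N$.

\textbf{Step 3}: $k$ commutes with $N$.

Fix $h\in N$, and let $\Gamma_K$ be the normalizer of $K$ in $\Gamma$. A finite index subgroup of $\Gamma_K$ centralizes $k$, so every element of $H$ has a finite $\Gamma_K$-orbit. Choose increasing finite $\Gamma_K$-invariant sets $T_n\subseteq\Lambda\setminus\{e\}$ that contain $k$ and whose union contains $H\setminus\{e\}$. Choose also increasing finite sets $S_n$ with union $\Lambda$.

Suppose that for each $n$ there is $g_n\in\Gamma$ such that $S_n\cap\cj{g_n}{T_n}=\emptyset$ and $h$ does not normalize $\cj{g_n}{K}$. Since $K$ is finite, $g=(g_n)$ contradicts Step 2. So for some $n$, the condition $S_n\cap\cj{g}{T_n}=\emptyset$ with $g\in\Gamma$ implies $g^{-1}hg\in\Gamma_K$, and hence that $h$ normalizes $\cj{g}{T_n}$. By Proposition \ref{prop: generic}, $h$ commutes with $k$.

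\textbf{Step 4}: conclusion.

Let $M\lhd\Gamma$ be generated by all $k\in\Lambda$ with $E_Q(\tilde k)\ne0$. By Step 3, $N\cap M$ is abelian, so it is trivial by \eqref{eq: standing}. Let $\tilde N,\tilde M\le C$ be the preimages of $N,M$. Every $g\in C\setminus\tilde M$ is orthogonal to $Q$, so $Q\subseteq L(\tilde M)$. If $g\in C$ and $E(g)\ne0$, then the computation \eqref{eq: diagonal coefficient}, with $E$ in place of $E_Q$, shows that $g\in\tilde N$. Thus $P\subseteq L(\tilde N)$. For such $g$, Lemma \ref{lem: basic}(2) now gives
\[
g^{-1}E(g)\in L(\tilde N)\cap Q\subseteq L(\tilde N\cap\tilde M)=L(V).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Proposition \ref{prop: central} with $V=\{e\}$ and $C=G$ gives $E(g)\in\mathbb Cg$ for all $g\in G$. Apply parts (3) and (4) of Lemma \ref{lem: basic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: examples}]
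The center of a finitely generated FC-group has finite index. In particular, all FC-groups are amenable, which gives (1). In (3), a non-trivial normal FC-subgroup would have finite index, so it would be finitely generated and virtually abelian. For (2), note that an abelian simple group is finite, and that a non-abelian FC-group has a proper normal subgroup of finite index. So an infinite simple group is not an FC-group.
\end{proof}

Two more lemmas are needed for Theorem \ref{thm: characterization}. The first carries information from a normal subgroup to the whole group. It may be compared with the commuting square results for crossed products in \cite{adjs2}.

\begin{lem}\label{lem: propagation}
If $E$ is diagonal on $N\lhd G$, then $g^{-1}E(g)\in L(\FC_G(N))$ for all $g\in G$.
\end{lem}

\begin{proof}
Each element of $N$ either lies in $P$ or is orthogonal to $P$. So any two of the subspaces $L^2(P)n\subseteq\ell^2(G)$, $n\in N$, are equal or orthogonal. Let $(e_j)$ be the projections onto the distinct ones. Fix $g\in G$, and put
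\[
m(s)=\sum_j|\langle e_j(g),gs\rangle|^2\qquad(s\in G).
\]
Then $\sum_sm(s)\le1$. For $n\in N$, the unitary $x\mapsto(\cj{g}{n})xn^{-1}$ of $\ell^2(G)$ fixes $g$ and sends $gs$ to $g(\cj{n}{s})$. It permutes the above subspaces, because $P$ is invariant and $N$ is normal. Hence $m(\cj{n}{s})=m(s)$, and $m$ is supported in $\FC_G(N)$. Finally, $E(g)$ is one of the vectors $e_j(g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: sums}]
Let $G=\bigoplus_iG_i$ and $G^{(i)}=\bigoplus_{j\ne i}G_j$. Since the summands are i.c.c., $\FC_G(G^{(i)})=G_i$ and $\FC_G(G_i)=G^{(i)}$. For $g\in G_i$, Lemma \ref{lem: basic} gives $E(g)\in P\cap L(G_i)$. This is a subgroup algebra by assumption, so $E$ is diagonal on $G_i$. By Lemma \ref{lem: propagation}, $g^{-1}E(g)\in\bigcap_iL(G^{(i)})=\mathbb C$ for every $g\in G$.
\end{proof}

The second lemma explains Definition \ref{def: rigid}. For an abelian normal subgroup $V\lhd G$, we consider families of weakly closed subspaces $J_g\subseteq L(V)$, $g\in C_G(V)$, such that
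\begin{equation}\label{eq: family}
J_gJ_h\subseteq J_{gh},\qquad J_g^*=J_{g^{-1}},\qquad v^{-1}\in J_v,\qquad tJ_gt^{-1}=J_{tgt^{-1}}
\end{equation}
for all $g,h\in C_G(V)$, $v\in V$ and $t\in G$.

\begin{lem}\label{lem: graded}
Assume conditions \textup{(i)} and \textup{(ii)} of Theorem \ref{thm: characterization}. Let $W\le N_0$ be normal subgroups of $G$, with $W$ abelian. If $g^{-1}E(g)\in L(W)$ for all $g\in N_0$, then $E$ is diagonal on $N_0$.
\end{lem}

\begin{proof}
The map $E$ preserves $L(N_0)$. So the expectation onto $P\cap L(N_0)$ agrees with $E$ on $N_0$ and vanishes on $G\setminus N_0$. Replacing $P$ by $P\cap L(N_0)$, we may assume that $N_0=G$.

By (R1), $P'\cap L(W)=L(V)$ and $P\cap L(V)=L(V_0)$ for normal subgroups $V_0\le V$ of $G$. By Lemma \ref{lem: basic} and (i), we have $g^{-1}E(g)\in L(V)$ for all $g$, and $P\subseteq L(C_G(V))$. For $g\in C_G(V)$, put
\[
J_g=\{z\in L(V):gz\in P\}.
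\]
This family satisfies \eqref{eq: family}, and $J_e=L(V_0)$. Since $E(g)\in gJ_g$, the spaces $gJ_g$ span a weakly dense subspace of $P$.

If $z\in J_g$, then $z^*z\in L(V_0)$, and the partial isometry in the polar decomposition of $z$ lies in $J_g$. Sum a maximal family of non-zero partial isometries in $J_g$ with orthogonal supports. We obtain a partial isometry $y_g\in J_g$ whose support $p_g\in L(V_0)$ dominates the supports of all elements of $J_g$. Then $J_g=y_gL(V_0)$, because $z=y_g(y_g^*z)$ for $z\in J_g$.

By \eqref{eq: family}, we have $p_gp_h\le p_{gh}$, $p_{g^{-1}}=p_g$, $p_v=1$ and $tp_gt^{-1}=p_{tgt^{-1}}$. So $\xi\mapsto\{g:p_g(\xi)=1\}/V$ is an equivariant map from $\widehat V$ to the subgroups of $C_G(V)/V$. By (R2), there is $N\lhd G$ with $V\le N\le C_G(V)$ such that $y_g$ is unitary for $g\in N$ and zero otherwise.

By \eqref{eq: family} again, $\theta(g)=y_g^*\,\cU(L(V_0))$ is an equivariant homomorphism on $N$ that extends the canonical map on $V$. By (R3), for each $g\in N$ there is $v\in V$ with $J_g=vL(V_0)$. Hence $P$ is generated by group elements, and $E$ is diagonal.
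\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: characterization}]
Assume first that $G$ has the ISR property. Let $N\lhd G$ and $g\in\FC_G(N)$. The invariant subalgebra $L(N)'\cap L(G)$ contains the sum of the elements of $\cj{N}{g}$. As it is a subgroup algebra, it contains $g$. This proves (i).

Let $V\lhd G$ be abelian. Condition (R1) is clear. For any family as in \eqref{eq: family}, the weakly closed span of the spaces $gJ_g$ is an invariant subalgebra, and hence a subgroup algebra. Moreover, $gJ_g$ depends only on the coset $gV$. Projecting onto $\ell^2(gV)$, we see that the $L^2$-closure of each non-zero $J_g$ contains an element of $V$. We apply this twice.
\begin{itemize}
\item Given $\xi\mapsto N_\xi$ as in (R2), let $p_g$ be the indicator function of $\{\xi:gV\in N_\xi\}$, and take $J_g=p_gL(V)$. We get $p_g\in\{0,1\}$, which proves (R2).
\item Given $\theta$ as in (R3), choose representatives $z_g$ of $\theta(g)$. Take $J_g=z_g^*L(V_0)$ for $g\in N$, and $J_g=0$ otherwise. For each $g\in N$ we get $z_gv\in L(V_0)$ for some $v\in V$, which proves (R3).
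\end{itemize}

Conversely, assume (i) and (ii). By (i) and Lemma \ref{lem: basic}(1), we have $L(N)'\cap L(G)=L(C_G(N))$ for every $N\lhd G$. Applying the same two facts to both $N$ and $C_G(N)$, we obtain:
\begin{equation}\label{eq: double centralizer}
\begin{gathered}
\text{if $x\in L(G)$ commutes with $C_G(N)$ and with a finite index}\\
\text{subgroup of $N$, then $x\in L(Z(C_G(N)))$.}
\end{gathered}
\end{equation}

Call $N\lhd G$ \emph{good} if the expectation onto every invariant subalgebra is diagonal on $N$. Put
\[
C=\bigcap_{N\text{ good}}C_G(N),\qquad V=Z(C).
\]
For every invariant subalgebra $P$, the expectation $E$ preserves $L(C)$, since $L(C)$ consists of the elements fixed by all good subgroups. By Lemma \ref{lem: propagation} and (i), we have $g^{-1}E(g)\in L(C)$ for all $g\in G$. In view of Lemma \ref{lem: graded} and Lemma \ref{lem: basic}(4), it remains to prove that $C=V$.

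\textbf{Step 1}: every abelian normal subgroup $A$ of $G$ is good.

For $a\in A$, the element $E(a)$ commutes with $C_G(A)\supseteq A$. By \eqref{eq: double centralizer}, it lies in $P\cap L(Z(C_G(A)))$. This is a subgroup algebra by (R1), so Lemma \ref{lem: basic}(3) applies.

Consequently, every abelian normal subgroup of $G$ that is contained in $C$ is contained in $V$. So if the element $x$ in \eqref{eq: double centralizer} lies in $L(C)$, then $x\in L(V)$.

Suppose now that $C\ne V$. If $C/V$ has a non-trivial FC-subgroup that is normal in $G/V$, let $N\le C$ be its preimage. Otherwise let $N=C$. In both cases $N$ properly contains $V$. We show that $N$ is good.

\textbf{Step 2}: if $L(V)\subseteq P\subseteq L(C)$, then $E$ is diagonal on $N$.

By Lemma \ref{lem: graded}, it suffices to show that $g^{-1}E(g)\in L(V)$ for $g\in N$. If $C/V$ has no non-trivial FC-subgroup normal in $G/V$, this is Proposition \ref{prop: central}. Otherwise $N/V$ is an FC-group, so the elements $n\in N$ with $\cj{n}{g}\in gV$ form a finite index subgroup of $N$. If $\cj{n}{g}=gv$, then $nE(g)n^{-1}=E(g)v$, so $n$ commutes with $g^{-1}E(g)$. This element lies in $L(C)$ and also commutes with $C_G(N)$. By Step 1, it lies in $L(V)$.

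\textbf{Step 3}: $E$ is diagonal on $N$ for every invariant subalgebra $P$.

Let $P_1$ be generated by $P\cap L(C)$ and $L(V)$, and let $E_1$ be the expectation onto $P_1$. Since $E(L(C))=P\cap L(C)\subseteq P_1$, we have $E=E\circ E_1$ on $L(C)$. Put $K=N\cap P_1$, a normal subgroup of $G$. By Step 2, $E_1$ vanishes on $N\setminus K$, and hence so does $E$.

For $g\in K$, the element $g^{-1}E(g)\in L(C)$ commutes with $P$ and with $L(V)$, and therefore with $K\subseteq P_1$. It also commutes with $C_G(K)$. By Step 1, it lies in $L(V)$. Lemma \ref{lem: graded} shows that $E$ is diagonal on $N$.

Thus $N$ is good, so $C$ centralizes $N$. This gives $N\le Z(C)=V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: iff}]
One direction is Theorem \ref{thm: main}. For the other, let $G$ have the ISR property, and let $N\lhd G$ be an FC-group. By (i), $N\le\FC_G(N)=C_G(N)$, so $N$ is abelian. The fixed point algebra of the inversion automorphism of $L(N)$ is invariant, and it contains $v+v^{-1}$ for all $v\in N$. As it is a subgroup algebra, it contains $N$. So $N$ is an elementary abelian $2$-group, and is trivial by assumption. The last assertion follows because torsion-free FC-groups are abelian \cite[Section 14.5]{rob}.
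\end{proof}

\end{document}
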